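\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\title{Triangulated three-manifolds\\
(and the cycle pairings that count them)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A triangulated closed $3$-manifold can be rebuilt from its vertex links by pairing cycles of equal length. We use this description to count such manifolds. Up to isomorphism, the number of simplicial complexes with $n$ tetrahedra that triangulate a closed $3$-manifold is $n^{n/10}e^{O(n)}$, and the number with $v$ vertices is $v^{(1/10+o(1))v^2}$. For triangulations of the $3$-sphere, both upper bounds hold with a constant strictly smaller than $1/10$. With high probability, a uniformly random triangulation with $n$ tetrahedra has $O(n/\log n)$ vertices and is a connected sum of $n/10-O(n/\log n)$ sphere bundles over the circle and a residual manifold that needs only $O(n/\log n)$ tetrahedra. The proofs combine cycle pairing, random vertex orders, edge contraction in planar links, and harmonious colorings.
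\end{abstract}
\noindent\textit{2020 Mathematics Subject Classification.} 05A16, 05E45, 57Q15, 60C05.
\par\smallskip
\noindent\textit{Keywords.} Triangulated manifold; fixed-point-free involution; cycle pairing; asymptotic enumeration; random $3$-manifold; lower bound theorem.

\section{Introduction}
\subsection{Background}
By a \emph{triangulation} we mean a finite connected simplicial complex whose underlying space is a closed $3$-manifold. Equivalently, the link of every vertex is a triangulated $2$-sphere. We study the numbers
\[
 T(n):=\#\{\text{triangulations with $n$ tetrahedra}\},\qquad
 V(v):=\#\{\text{triangulations with $v$ vertices}\},
\]
where isomorphic complexes are counted once.

The problem of estimating $T(n)$ arose in discrete models of quantum gravity. Ambj\o rn, Durhuus, and J\'onsson~\cite{ADJ} observed that the growth is factorial when the topology is unrestricted. Gluing the tetrahedra along a spanning tree and pairing the $2n+2$ remaining faces gives $T(n)\leq n^ne^{O(n)}$. Thus $\log T(n)$ has order $n\log n$, and the problem is to find the constant. Durhuus and J\'onsson~\cite{DJ} and Gromov~\cite{Gromov} asked whether the triangulations of the sphere alone are only exponentially many. Exponential bounds hold for locally constructible triangulations~\cite{DJ,BZ} and for those with a discrete Morse function having boundedly many critical faces~\cite{Benedetti}.

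The closest earlier work concerns colored triangulations, which are gluings of tetrahedra that respect a $4$-coloring of the vertices. Following a bound of Rivasseau~\cite{Rivasseau} for colored homology spheres, Chapuy and Perarnau~\cite{CP} proved that there are $n^{n/6}e^{O(n)}$ colored triangulations of orientable $3$-manifolds with $n$ tetrahedra, and that a random one has $o(n)$ vertices. Their argument uses the planarity of the links and an average over the colors. A colored triangulation need not be a simplicial complex, and a simplicial complex need not be colorable. Passing to the barycentric subdivision multiplies $n$ by $24$ and gives nothing beyond the elementary bound. To our knowledge, the constant for simplicial complexes has not been determined before, and the same is true for $V(v)$. There the elementary upper bound is $v^{v^2}e^{O(v^2)}$, while Nevo, Santos, and Wilson~\cite{NSW} constructed $e^{\Omega(v^2)}$ spheres.

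We show that both constants equal $1/10$. The number $10$ is familiar from face enumeration. Walkup~\cite{Walkup} proved that $f_1-4f_0+10\geq0$ for every triangulation with $f_0$ vertices and $f_1$ edges, and his handle additions raise this quantity by $10$. Murai and Novik~\cite{MN} showed that it is at least $10$ times the rank of the fundamental group. Their proof averages over vertex orders, as in Bagchi and Datta~\cite{BD}, and the relevant inequality for planar links is due to Burton, Datta, Singh, and Spreer~\cite{BDSS}. We find that the same average controls the number of triangulations.

Our encoding is phrased in terms of cycle pairing, following Burnette's study~\cite{Burnette} of fixed-point-free involution factorizations. There, an involution must exchange cycles of equal length in pairs, and each exchange is fixed by the image of one point. The count is therefore a number of pairings times a number of rotations, a formula that~\cite{Burnette} traces to Lugo and to Tout, Goupil, and Al-Ayyoub. The typical object is then described by removing its dominant pair and examining what remains. Both steps have analogues for triangulations.

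\subsection{The admissible pairings}
Let $f_i=f_i(M)$ be the number of $i$-dimensional faces of a triangulation $M$. Since $f_2=2f_3$ and the Euler characteristic vanishes, $f_1=f_0+f_3$. Put
\begin{equation}\label{eq:g}
 g(M):=f_1-4f_0+10=f_3-3f_0+10.
\end{equation}
The \emph{degree} of a vertex is its number of neighbors. A vertex of degree $k$ lies in $2k-4\geq4$ tetrahedra. Hence $5\leq f_0\leq f_3$ and $g(M)<f_3$. The \emph{degree} of an edge $xy$ is the number of tetrahedra containing it, which is also the degree of $y$ in the link $\lk x$. The letter $C$ denotes an absolute constant that may change from line to line.

\begin{definition}
A \emph{flag} is a tetrahedron with an ordering $(x,y,z,u)$ of its vertices. It \emph{lies on} the edge $xy$. For $i=0,1,2$, let $\tau_i$ interchange entries $i+1$ and $i+2$ of a flag. Let $\tau_3$ replace $u$ by the fourth vertex of the other tetrahedron containing $xyz$.
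\end{definition}

These are four fixed-point-free involutions of the $24f_3$ flags, and they satisfy
\begin{equation}\label{eq:relations}
 \tau_0\tau_2=\tau_2\tau_0,\qquad \tau_0\tau_3=\tau_3\tau_0,\qquad
 \tau_0=\tau_1\tau_0\tau_1\tau_0\tau_1.
\end{equation}
They determine $M$ up to isomorphism, because the vertices are the orbits of $\langle\tau_1,\tau_2,\tau_3\rangle$ and the tetrahedra are the orbits of $\langle\tau_0,\tau_1,\tau_2\rangle$. Together they act transitively on the flags. An automorphism that fixes a flag is therefore trivial, and $M$ has at most $24f_3$ automorphisms.

Two fixed-point-free involutions, drawn as perfect matchings, split their ground set into alternating cycles. We need the following form of the pairing principle.

\begin{lemma}[Cycle pairing; compare~\cite{Burnette}]\label{lem:pairing}
Let $\alpha,\beta$ be fixed-point-free involutions with $c_k$ alternating cycles on $2k$ points. An involution that commutes with both and preserves none of these cycles exchanges them in pairs of equal length. On each pair it is determined by the image of one point. Such involutions exist exactly when every $c_k$ is even, and their number is then $\prod_k(c_k-1)!!\,(2k)^{c_k/2}$.
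\end{lemma}
\begin{proof}
On an alternating cycle with $2k$ points, $\alpha$ and $\beta$ generate the regular action of the dihedral group of order $2k$. A bijection commuting with them is thus determined on that cycle by the image of one point, which may be any point of a cycle of the same length. Pair the cycles and choose one image for each pair.
\end{proof}

The flags beginning with $x$ are the ordered triangles of $\lk x$, so the links determine $\tau_1,\tau_2,\tau_3$. The flags beginning with $(x,y)$ form one alternating cycle of $\tau_2$ and $\tau_3$, and $\tau_0$ exchanges it with the cycle of $(y,x)$. A triangulation is therefore a list of links together with a cycle pairing that has one pair for each edge. The last relation in \eqref{eq:relations} makes most of these pairs redundant.

\begin{definition}
A set $A$ of edges is \emph{generating} if all edges can be obtained from it by repeating the following rule: when two edges of a triangle of the complex are present, add the third. For a triangulation $M$, put
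\[
 w(M):=\min\{|A|:A\text{ is generating}\}-f_0+1.
\]
\end{definition}

The rule never joins two components of a graph, so $w(M)\geq0$.

\begin{lemma}\label{lem:rigid}
Let $M$ and $M'$ be disjoint unions of triangulations whose flags are identified so that $\tau_i=\tau_i'$ for $i=1,2,3$. Let $A$ be a generating set of $M$. If $\tau_0$ and $\tau_0'$ agree at one flag on each edge of $A$, then $\tau_0=\tau_0'$.
\end{lemma}
\begin{proof}
Call an edge of $M$ \emph{settled} if $\tau_0$ and $\tau_0'$ agree at every flag on it. By Lemma~\ref{lem:pairing}, agreement at one such flag is enough. Suppose that $xyz$ is a triangle whose edges $xy$ and $xz$ are settled, and let $\varphi=(y,z,x,u)$ be a flag. In evaluating $\tau_1\tau_0\tau_1\tau_0\tau_1\varphi$, we apply $\tau_0$ only to $(y,x,z,u)$ and $(x,z,y,u)$, where it agrees with $\tau_0'$. By \eqref{eq:relations}, $\tau_0\varphi=\tau_0'\varphi$. Thus $yz$ is settled, and the lemma follows by induction.
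\end{proof}

Section~\ref{sec:enum} determines $T(n)$ up to an exponential factor, and Section~\ref{sec:vertices} finds the logarithmic equivalent of $V(v)$. Section~\ref{sec:reduced} improves the main inequality when the links have no separating triangles. Section~\ref{sec:handles} uses this to show that spheres are rare and to describe a random triangulation.

\section{Asymptotic enumeration of triangulations}\label{sec:enum}

\begin{theorem}\label{thm:main}
There are constants $c,C>0$ such that, for all sufficiently large $n$,
\[
 c^n\,n^{n/10}\leq T(n)\leq C^n\,n^{n/10}.
\]
The same bounds hold for the number of orientable triangulations.
\end{theorem}

\subsection{The encoding}
The first lemma charges a factor of order $N$ for each edge of a generating set. It is in the spirit of the bounds by critical faces in~\cite{Benedetti}.

\begin{lemma}\label{lem:code}
Consider the disjoint unions of triangulations on the vertex set $[v]=\{1,\ldots,v\}$ that have $N$ tetrahedra and a generating set of at most $a$ edges. Their number is at most $C^N(24N)^a$.
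\end{lemma}
\begin{proof}
By Tutte's enumeration~\cite{Tutte}, there are at most $16^k$ isomorphism classes of triangulated $2$-spheres with $k$ vertices. Fix a representative of each. The vertex degrees sum to $2(N+v)\leq4N$, so there are at most $C^N$ possibilities for the sequence of representatives $(L_1,\ldots,L_v)$ of the links.

Choose an isomorphism from each $L_x$ to $\lk x$. This identifies the flags with the ordered triangles of $L_1,\ldots,L_v$, on which $\tau_1,\tau_2,\tau_3$ are known. Now record a set of flags, one on each edge of the generating set, together with their images under $\tau_0$. There are at most $2^{24N}(24N)^a$ such records. By Lemma~\ref{lem:rigid}, the record determines $\tau_0$. The first entry of each flag is known, so the labeled complex is determined.
\end{proof}

\subsection{Random vertex orders}
Let $L$ be a triangulated $2$-sphere. Select each vertex independently with probability $p$, and let $\kappa_p(L)$ be the expected number of components of the graph induced by the selected vertices. Put $\kappa(L)=\int_0^1\kappa_p(L)\dd p$.

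A \emph{missing triangle} of $L$ is a $3$-cycle that is not a face. If $L$ has at least five vertices, an edge in no missing triangle is \emph{contractible}, and contracting it gives a triangulated sphere with one vertex fewer. Such an edge always exists. If there is a missing triangle, choose one that bounds a minimal disc and take an edge at an interior vertex of that disc.

\begin{lemma}\label{lem:contract}
Let $yz$ be a contractible edge of $L$, lying in the faces $ayz$ and $byz$. Then $\kappa(L)\leq\kappa(L/yz)+1/20$. If some path from $y$ to $z$ has $\ell\geq1$ interior vertices and avoids $a$ and $b$, then
\[
 \kappa(L)\leq\kappa(L/yz)+\frac1{20}-\int_0^1p^{\ell+1}(1-p)^3\dd p.
\]
\end{lemma}
\begin{proof}
Condition on the selected vertices other than $y$ and $z$. Suppose they induce $m$ components, and let $Y$ and $Z$ be the sets of those components adjacent to $y$ and to $z$. According as we select neither vertex, only $y$, only $z$, or both, the number of components is
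\[
 m,\qquad m+1-|Y|,\qquad m+1-|Z|,\qquad m+1-|Y\cup Z|.
\]
In $L/yz$ only the first and last values occur, with probabilities $1-p$ and $p$. Subtraction gives
\[
 \kappa_p(L)-\kappa_p(L/yz)=p(1-p)\,\E\bigl(1-|Y\cap Z|\bigr).
\]
The set $Y\cap Z$ is nonempty if $a$ or $b$ is selected, and also if all interior vertices of the path are selected. The expectation is therefore at most $(1-p)^2$ in general, and at most $(1-p)^2(1-p^\ell)$ when the path exists. Now integrate, using $\int_0^1p(1-p)^3\dd p=1/20$.
\end{proof}

\begin{lemma}[Burton--Datta--Singh--Spreer~\cite{BDSS}]\label{lem:link}
If $L$ has $k$ vertices, then $\kappa(L)\leq(k+12)/20$.
\end{lemma}
\begin{proof}
For $k=4$ we have $\kappa(L)=\int_0^1(1-(1-p)^4)\dd p=4/5$. Apply Lemma~\ref{lem:contract} inductively.
\end{proof}

\begin{proposition}\label{prop:order}
Every triangulation $M$ satisfies
\[
 w(M)\leq\sum_x\kappa(\lk x)-f_0+1\leq\frac{g(M)}{10}.
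\]
\end{proposition}
\begin{proof}
Give the vertices independent times, uniform on $[0,1]$. For each vertex $x$, consider the subgraph of $\lk x$ induced by the earlier vertices. Put into $A$ one edge from $x$ to each component of this subgraph.

The set $A$ is generating. Indeed, suppose that all edges between vertices earlier than $x$ have been obtained. If $xy$ has been obtained and $yz$ is an edge of the subgraph, then the triangle $xyz$ supplies $xz$. Hence all edges from $x$ to earlier vertices are obtained as well.

Conditioning on the time of each vertex gives $\E|A|=\sum_x\kappa(\lk x)$, which proves the first inequality. By Lemma~\ref{lem:link}, this sum is at most $(2f_1+12f_0)/20$. The second inequality now follows from \eqref{eq:g}.
\end{proof}

\begin{example}\label{ex:join}
The join of two $k$-cycles is a $3$-sphere with $2k$ vertices and $k^2$ tetrahedra. Every vertex has degree $k+2$ and lies in $2k$ tetrahedra. A spanning path in each cycle and one edge between the cycles form a generating set. Thus $w=0$, although $g=k^2-6k+10$.
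\end{example}

\subsection{Pairing tetrahedra}
For $u\geq5$, let $B_u$ be the boundary of the union of the $4$-simplices $\{i,\ldots,i+4\}$, $1\leq i\leq u-4$. It is a $3$-sphere with $u$ vertices, $3u-10$ tetrahedra, and degrees at most $8$.

Take two ordered tetrahedra $(a_1,\ldots,a_4)$ and $(a_5,\ldots,a_8)$ of a complex that are disjoint and have no edge between them. To attach a \emph{tube}, delete them and insert the other twelve tetrahedra of $B_8$, with $a_i$ in place of $i$. This joins the two holes by a copy of $S^2\times[0,1]$ and is a form of Walkup's handle addition. The result is again a simplicial closed $3$-manifold. It has the same vertices and ten more tetrahedra. The new edges run between the two deleted tetrahedra, and each $a_i$ gains at most four neighbors. In an orientable triangulation, one of the two orders of $a_7,a_8$ preserves orientability, and then the tube adds a summand $S^2\times S^1$.

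The twelve inserted tetrahedra are connected through common triangles. Consequently the new complex and its flag $(a_1,a_2,a_3,a_5)$ determine the tube and the old complex.

\begin{proposition}\label{prop:lower}
Let $n\geq3u$ and $n\equiv3u\pmod{10}$. Put $r=(n-3u+10)/10$ and $\Delta=8(n/u)^4$, and suppose that $u\geq40\Delta^2$. Then the connected sum of $r$ copies of $S^2\times S^1$ has at least
\[
 \frac{r!}{480^r\,u!}
\]
nonisomorphic triangulations with $n$ tetrahedra, $u$ vertices, and vertex degrees at most $\Delta$.
\end{proposition}
\begin{proof}
Starting from $B_u$, attach $r$ tubes in rounds, always preserving orientability. A round that begins with $m$ tetrahedra attaches $\lceil m/10\rceil$ tubes, using only tetrahedra that were present at its start. The last round may be shorter.

A complete round at least doubles the number of tetrahedra, and $3u-10\geq2u$. The number $J$ of rounds therefore satisfies $2^J\leq n/u$. A vertex of degree $k$ lies in fewer than $2k$ tetrahedra, so its degree after one round is at most $9k$. All degrees thus stay below $8\cdot9^J\leq\Delta$.

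Consider the $i$th tube, attached in a round that began with $m\geq u$ tetrahedra. More than $4m/5$ of these are still present. At most $4\Delta$ vertices are in or adjacent to a given tetrahedron, and they lie in at most $8\Delta^2\leq m/5$ tetrahedra. There are thus at least $(4m/5)(3m/5)$ choices. If $m_i$ is the number of tetrahedra after this step, then $m_i\leq3m$, so the number of choices is at least $m_i^2/20$.

The $i$th step can be undone from one of $24m_i$ flags. The number of distinct final complexes on $[u]$ is therefore at least $\prod_{i=1}^r(m_i/480)\geq r!/480^r$. An isomorphism class contains at most $u!$ of them.
\end{proof}

\subsection{Proof of the asymptotic estimate}
A triangulation with $n$ tetrahedra and $v$ vertices has at least $v!/(24n)$ distinct labelings by $[v]$. By Proposition~\ref{prop:order}, it has a generating set of at most $v-1+n/10$ edges. Lemma~\ref{lem:code} shows that the number of such triangulations is at most
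\begin{equation}\label{eq:unlabel}
 C^n\,\frac{(24n)^{v}}{v!}\,(24n)^{n/10}\leq C^ne^{24n}(24n)^{n/10}.
\end{equation}
Summation over $v\leq n$ gives the upper bound.

For the lower bound, let $u$ be the least integer with $u\geq n/\log n$ and $3u\equiv n\pmod{10}$. Proposition~\ref{prop:lower} applies for large $n$. Here $r=n/10-O(n/\log n)$, so $r!=n^{n/10}e^{O(n)}$, while $u!=e^{O(n)}$. The triangulations produced are orientable. This proves Theorem~\ref{thm:main}.

\section{Enumeration by the number of vertices}\label{sec:vertices}
The triangulations constructed above are sparse. To count by vertices, we fold them onto a nearly complete graph.

\begin{theorem}\label{thm:vertices}
As $v\to\infty$, we have $\log V(v)\sim\frac1{10}v^2\log v$.
\end{theorem}

A proper vertex coloring is \emph{harmonious} if no pair of colors appears on two different edges.

\begin{proposition}[Edwards~\cite{Edwards}]\label{prop:edwards}
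Fix $\Delta$ and $\varepsilon>0$. If $m$ is sufficiently large, every graph with $m$ edges and maximum degree at most $\Delta$ has a harmonious coloring with at most $(1+\varepsilon)\sqrt{2m}$ colors.
\end{proposition}

Identifying two vertices of the same color would disconnect their common link. The next operation repairs this defect.

\begin{lemma}\label{lem:merge}
In a simplicial closed $3$-manifold, let $y,y'$ be distinct nonadjacent vertices with no common neighbor. Suppose that $a_1a_2a_3y$ and $y'a_5a_6a_7$ are tetrahedra and that no edge joins $\{a_1,a_2,a_3\}$ to $\{a_5,a_6,a_7\}$. Identify $y$ and $y'$ to a vertex $a_4$, delete the two tetrahedra, and insert the other nine tetrahedra of $B_7$. The result is a simplicial closed $3$-manifold. Its new edges join $\{a_1,a_2,a_3\}$ to $\{a_5,a_6,a_7\}$.
\end{lemma}
\begin{proof}
The link of $a_4$ is obtained from the disjoint spheres $\lk y$ and $\lk y'$ by removing a triangle from each and joining the holes by an annulus. In the link of any other $a_i$, a triangle is replaced by a disc whose interior vertices are new. The remaining links keep their isomorphism types. Thus every link is a sphere.
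\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertices}]
A triangulation with $v$ vertices has $f_3<f_1<v^2/2$. Theorem~\ref{thm:main} therefore gives $V(v)\leq v^{v^2/10}e^{O(v^2)}$.

For the lower bound, fix $0<\varepsilon<10^{-5}$, let $v$ be large, and put
\[
 n=\bigl\lfloor(1-4\varepsilon)^2v^2/2\bigr\rfloor,\qquad
 k=\lfloor\varepsilon v/1000\rfloor,\qquad u=\varepsilon^3v^2+O(1),
\]
with $3u\equiv n\pmod{10}$. Let $Y$ be one of the triangulations supplied by Proposition~\ref{prop:lower}. Its degrees are bounded in terms of $\varepsilon$. It has $n+u$ edges, so Proposition~\ref{prop:edwards} colors it harmoniously with at most $(1-2\varepsilon)v$ colors.

Every vertex lies in at least four tetrahedra. By Hall's theorem, we may choose distinct tetrahedra $F_y\ni y$ for the vertices $y$ of $Y$. The \emph{load} of a vertex is the number of chosen tetrahedra containing it. Each load is bounded in terms of $\varepsilon$, and their sum is $4u$. Split every color class into parts of total load at most $k$, all but one of which have load at least $k/2$. This adds at most $8u/k\leq\varepsilon v$ colors. We obtain a harmonious coloring by $[q]$, with $q\leq(1-\varepsilon)v$.

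Adjoin a disjoint union $R$ of $500$ copies of the join in Example~\ref{ex:join}. Its vertex set $W$ has size $1000k\leq\varepsilon v$, and it has $500k^2$ tetrahedra. Give each vertex of $W$ a new color of its own. We process the vertices $y$ of $Y$ one at a time, writing $y^-$ for the previously processed vertex of the same color, if there is one.
\begin{enumerate}
\item Choose an unused tetrahedron $G_y$ of $R$ with no neighbor of any color occurring in $F_y$. If $y^-$ exists, require also that $G_y$ be disjoint from $G_{y^-}$ and have no edge to it.
\item Attach a tube from $F_y$ to $G_y$, with $a_4=y$. It contains three tetrahedra that consist of $y$ and three vertices of $G_y$.
\item If $y^-$ exists, merge it with $y$ by Lemma~\ref{lem:merge}, using one of these tetrahedra at $y$ and an unused one at $y^-$.
\end{enumerate}
The conditions in the first step keep the coloring harmonious. In particular, $y$ and $y^-$ are nonadjacent and have no common neighbor, so the merge is allowed.

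We check that $G_y$ always exists. By the load bound, the vertices of one color in $[q]$ have at most $4k$ neighbors in $W$ altogether. A vertex of $W$ lies in $2k$ tetrahedra of $R$. Each of these leads to at most two merges, and a merge adds at most three neighbors. The vertex therefore has at most $14k$ neighbors in $W$. The first step thus excludes at most $16k+4(14k+1)\leq76k$ vertices, which lie in at most $152k^2$ tetrahedra of $R$. At most $u\leq11k^2$ tetrahedra have been used, so a choice remains.

At the end, each color in $[q]$ is a single vertex. Discard any untouched components of $R$, and subdivide tetrahedra that have a vertex in $W$ until there are exactly $v$ vertices. Label the resulting triangulation by $[v]$, using the colors as the first $q$ labels.

Its tetrahedra contained in $[q]$ are the color sets of the tetrahedra of $Y$ other than the $F_y$. Given $q$ and the $u$ missing color sets, we therefore know the color sets of all tetrahedra of $Y$. Distinct triangles of $Y$ have distinct color sets, so these data determine how the tetrahedra are glued, and hence determine $Y$. With $r=(n-3u+10)/10$, we conclude that
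\[
 V(v)\geq\frac{r!}{480^r\,u!\,v!\,v^{4u+1}}.
\]
The logarithm of the right side is $(1/10-O(\varepsilon))v^2\log v$ for large $v$. Letting $\varepsilon$ tend to zero finishes the proof.
\end{proof}

\section{Reduced triangulations}\label{sec:reduced}
Call a triangulation \emph{reduced} if no vertex link has a missing triangle. For such triangulations, Proposition~\ref{prop:order} can be improved by a fixed amount per tetrahedron. Two mechanisms are needed. Edges of small degree give a saving in Lemma~\ref{lem:contract}, while edges of large degree give small generating sets directly, as in Example~\ref{ex:join}.

\begin{proposition}\label{prop:gap}
Put $\delta=10^{-27}$. If $M$ is reduced, has $n$ tetrahedra, and is not the boundary of the $4$-simplex, then
\[
 w(M)\leq\frac{g(M)}{10}-\delta n.
\]
\end{proposition}
\begin{proof}
Every edge has degree at least $4$. Indeed, if $xy$ had link $abc$, this $3$-cycle would be a face of both $\lk x$ and $\lk y$. All five tetrahedra on $x,y,a,b,c$ would then be present, and they would make up $M$.

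Put $K=10^4$. Call an edge \emph{heavy} if its degree exceeds $K$, and \emph{light} otherwise. The number $h$ of heavy edges is at most $6n/K$. A tetrahedron has \emph{type I} if three of its light edges meet at a vertex. Otherwise its heavy edges cover all four vertices. It then has \emph{type II} if there are exactly two of them, necessarily opposite, and \emph{type III} if there are more. Let $n_1,n_2,n_3$ count the three types. Counting incidences between light edges and tetrahedra gives
\[
 4(n-h)\leq4(f_1-h)\leq6n_1+4n_2+3n_3,
 \qquad\text{so}\qquad n_3\leq2n_1+4h.
\]

Suppose first that $n_1\leq n/1000$. Then $n_1+n_3\leq0.0054\,n$. Let $A$ contain the heavy edges, all edges of the tetrahedra of types I and III, and, for each heavy edge $yz$, one other edge of a triangle containing $yz$. Then $|A|\leq2h+6(n_1+n_3)\leq0.034\,n$.

Let $x_1,\ldots,x_k$ be the cycle around a heavy edge $yz$. Every edge $x_ix_{i+1}$ belongs to $A$, because it is heavy whenever $yzx_ix_{i+1}$ has type II. Starting from the one extra edge, we therefore obtain all the edges $x_iy$ and $x_iz$. Every light edge of a tetrahedron of type II has this form, so $A$ is generating. Moreover, each vertex lies on a heavy edge or in a tetrahedron of type I. Hence $f_0\leq2h+4n_1\leq0.006\,n$ and $g(M)\geq0.98\,n$. In this case $g(M)/10-w(M)\geq0.06\,n$.

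Now suppose that $n_1>n/1000$. Call a face of $\lk x$ \emph{light} if its three vertices have degree at most $K$ in $\lk x$, and let $\lambda_x$ be the number of light faces. Then $\sum_x\lambda_x\geq n_1$. A light face meets or is adjacent to at most $3K^2$ light faces. We may thus choose at least $\lambda_x/(3K^2)$ of them that are pairwise disjoint and have no edges between them.

Let $ayz$ be a chosen face, and let $byz$ be the other face of $\lk x$ on $yz$. The edge $yz$ is contractible because there are no missing triangles. The vertices $a$ and $b$ are not adjacent, since otherwise $aby$ would be a face and $y$ would have degree $3$. The cycle around $a$, with $yz$ removed, is therefore a path from $y$ to $z$ that avoids $a$ and $b$ and has at most $K-2$ interior vertices.

Contract one such edge in each chosen face, in turn. A contraction does not affect the faces containing a vertex of any other chosen face, so the second part of Lemma~\ref{lem:contract} applies every time. Applying Lemma~\ref{lem:link} to the sphere that remains, we get
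\[
 \kappa(\lk x)\leq\frac{\deg x+12}{20}-\frac{\beta\lambda_x}{3K^2},\qquad
 \beta=\int_0^1p^{K-1}(1-p)^3\dd p=\frac6{K(K+1)(K+2)(K+3)}.
\]
Proposition~\ref{prop:order} now gives $w(M)\leq g(M)/10-\beta n/(3000K^2)$, and $\beta/(3000K^2)>\delta$.
\end{proof}

The boundary of the $4$-simplex has $w=g=0$. Since $g<f_3$, every reduced triangulation therefore satisfies
\begin{equation}\label{eq:gap}
 w(M)\leq\Bigl(\frac1{10}-\delta\Bigr)g(M).
\end{equation}

\section{Many handles and the residual manifold}\label{sec:handles}
\subsection{Cutting and splitting}
Suppose that $abc$ is a missing triangle of $\lk x$. We remove it by one of two operations that are standard in the study of face numbers; see~\cite{Walkup,LSS}.

If $abc$ is a triangle of the complex, the four triangles on $x,a,b,c$ form an embedded sphere, and the tetrahedron $xabc$ is absent. We \emph{cut} along this sphere and cap the two holes with new tetrahedra. This gives a simplicial closed $3$-manifold with four more vertices and two more tetrahedra. A separating cut expresses a component as a connected sum. A nonseparating cut removes a summand that is an $S^2$-bundle over $S^1$; see~\cite[Chapter~3]{Hempel}.

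Otherwise we \emph{split} $x$. The cycle $abc$ divides $\lk x$ into discs $D'$ and $D''$. Replace the star of $x$ by the cones from two new vertices $x'$ and $x''$ over the spheres $D'\cup\{abc\}$ and $D''\cup\{abc\}$. The underlying manifold is unchanged. There is one more vertex, and there are two new tetrahedra $x'abc$ and $x''abc$.

By \eqref{eq:g}, the sum of $g$ over the components is unchanged by a separating cut, drops by $10$ in a nonseparating cut, and drops by $1$ in a split. Start with a triangulation $M$ having $n$ tetrahedra, and perform $r$ nonseparating cuts, $s$ splits, and $t$ separating cuts. There are then $t+1$ components $M_0,\ldots,M_t$, with $N=n+2(r+s+t)$ tetrahedra in all, and
\begin{equation}\label{eq:budget}
 0\leq\sum_{j=0}^tg(M_j)=g(M)-10r-s\leq n-10r.
\end{equation}
The first inequality comes from Proposition~\ref{prop:order}. Hence $r+s\leq n$. Since $5(t+1)\leq N$, we also have $t\leq n$ and $N\leq5n$.

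The process therefore ends in a disjoint union $M^*$ of reduced triangulations. Fix one such reduction for each isomorphism class, and write $r(M)$ for its number of nonseparating cuts. Then $M$ is a connected sum of $M_0,\ldots,M_t$ and $r(M)$ sphere bundles.

\subsection{Reversing the reduction}
Each step keeps the existing tetrahedra, up to a renaming of vertices, and creates two new ones with a natural bijection between their vertices. These bijections define an involution $\rho$ on the flags of all the new tetrahedra of $M^*$. It commutes with $\tau_0,\tau_1,\tau_2$. In each split, \emph{mark} the twelve new flags whose first three entries are $a,b,c$ in some order.

\begin{lemma}\label{lem:reverse}
The pair $(M^*,\rho)$ determines $M$ and has at most $24N$ automorphisms. Moreover, $\rho$ is determined by $M^*$, the set of new flags, the set of marked flags, and one pair $(\varphi,\rho\varphi)$ from each cut.
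\end{lemma}
\begin{proof}
Consider a single step and a flag $\varphi$ that existed before it. The former value of $\tau_3\varphi$ equals the new value unless that is a flag of a new tetrahedron, in which case it equals $\tau_3\rho\tau_3\varphi$. Now let $\tau_3$ refer to $M^*$. By downward induction on $i$, the value of this involution at a flag $\varphi$ after step $i$ is the first term of
\begin{equation}\label{eq:walk}
 \tau_3\varphi,\quad\tau_3\rho\tau_3\varphi,\quad\tau_3\rho\tau_3\rho\tau_3\varphi,\quad\ldots
\end{equation}
that was not created by a later step. Taking $i=0$ recovers the four involutions of $M$. Each new tetrahedron is adjacent to an older one when it is created, so $\tau_0,\ldots,\tau_3,\rho$ act transitively on the flags of $M^*$. This bounds the number of automorphisms.

Let $\varphi$ be marked at step $i$. Just after that step, its neighbor across $abc$ is $\rho\varphi$. By \eqref{eq:walk}, the alternating cycle of $\tau_3$ and $\rho$ through $\varphi$ consists of $\varphi$, $\rho\varphi$, and flags created after step $i$. None of these later flags is marked, since the cycle through such a flag could not contain the older flag $\varphi$. The cycle thus has exactly two marked flags.

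Suppose that $\rho'$ comes from another reduction with the same data. We show that $\rho'=\rho$ on the flags created at step $i$ of the first reduction, assuming this for all later steps. As both involutions commute with $\tau_0,\tau_1,\tau_2$, agreement at one of these flags is enough. For a cut, it is part of the data. For a split, take a marked flag $\varphi$. The walk \eqref{eq:walk} is the same for $\rho$ and $\rho'$ until it reaches the marked flag $\rho\varphi$. This must be the other marked flag on the alternating cycle of $\tau_3$ and $\rho'$ through $\varphi$, so $\rho'\varphi=\rho\varphi$.
\end{proof}

\begin{proposition}\label{prop:handles}
The number of triangulations with $n$ tetrahedra and $r(M)=r$ is at most
\[
 C^n\,n^{n/10-\delta(n-10r)}.
\]
\end{proposition}
\begin{proof}
Fix $s$, $t$, and the number $v$ of vertices of $M^*$. There are $O(n^3)$ possibilities for these. By \eqref{eq:gap} and \eqref{eq:budget}, $M^*$ has a generating set of at most
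\[
 a=v-(t+1)+\Bigl(\frac1{10}-\delta\Bigr)(n-10r)
\]
edges. Lemma~\ref{lem:code} gives at most $C^N(24N)^a$ possibilities for $M^*$ with its vertices labeled by $[v]$. By Lemma~\ref{lem:reverse}, $\rho$ is then specified by three sets of flags and $r+t$ images, which allows at most $2^{72N}(24N)^{r+t}$ choices. Each $M$ gives at least $v!/(24N)$ labeled pairs $(M^*,\rho)$, and a pair determines $M$. Since
\[
 a+r+t=v-1+\frac n{10}-\delta(n-10r)
\]
and $N\leq5n$, the calculation in \eqref{eq:unlabel} finishes the proof.
\end{proof}

\subsection{Spheres and random triangulations}
Write $b_1$ for the first rational Betti number.

\begin{theorem}\label{thm:spheres}
The number of triangulations with $n$ tetrahedra and $b_1\leq b$ is at most $C^nn^{n/10-\delta(n-10b)}$. In particular, the $3$-sphere has at most $C^nn^{(1/10-\delta)n}$ triangulations with $n$ tetrahedra, and at most $C^{v^2}v^{(1/10-\delta)v^2}$ with $v$ vertices.
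\end{theorem}
\begin{proof}
Each sphere bundle summand contributes $1$ to $b_1$, so $r(M)\leq b_1(M)$. Sum the bound of Proposition~\ref{prop:handles} over $r\leq\min(b,n/10)$. For the last assertion, take $b=0$ and sum over $n<v^2/2$.
\end{proof}

Together with Theorems~\ref{thm:main} and~\ref{thm:vertices}, this shows that spheres form a superexponentially small proportion of all triangulations, whichever measure of size is used. The same proposition identifies the typical triangulation.

\begin{theorem}\label{thm:random}
Choose $M$ uniformly from the isomorphism classes of triangulations with $n$ tetrahedra. For large $n$, the following hold with probability at least $1-e^{-n}$.
\begin{enumerate}
\item $M$ has $O(n/\log n)$ vertices.
\item $M$ is a connected sum of $n/10-O(n/\log n)$ $S^2$-bundles over $S^1$ and a closed $3$-manifold that has a triangulation with $O(n/\log n)$ tetrahedra.
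\item $b_1(M)=n/10+O(n/\log n)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main} and Proposition~\ref{prop:handles}, the probability that $n-10r(M)>D$ is at most $C^nn^{-\delta D}$. This is below $e^{-n}$ when $D$ is a sufficiently large constant times $n/\log n$. Assume that $n-10r(M)\leq D$.

By \eqref{eq:g} and \eqref{eq:budget}, we have $3f_0-10=n-g(M)\leq n-10r(M)\leq D$, which proves the first assertion. Next, discard the components $M_j$ that are boundaries of $4$-simplices, since they do not affect the connected sum. Each remaining component has at most $g(M_j)/(10\delta)$ tetrahedra, by Proposition~\ref{prop:gap} and $w\geq0$. By \eqref{eq:budget}, they have at most $D/(10\delta)$ tetrahedra in all. A connected sum can be triangulated by deleting a tetrahedron from each summand and gluing the boundaries, so the second assertion follows. The third follows from the second, because the first Betti number of the residual manifold is at most its number of edges.
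\end{proof}

\section{Concluding remarks}
Theorems~\ref{thm:main} and~\ref{thm:vertices} give the factorial growth rate of triangulated $3$-manifolds by tetrahedra and by vertices. Theorem~\ref{thm:random} explains the first rate. Nearly all of a random triangulation is spent on handles, at ten tetrahedra each, and each handle contributes one factor of order $n$ to the count. We do not know whether $(T(n)/n^{n/10})^{1/n}$ converges.

Theorem~\ref{thm:spheres} does not answer the question of Durhuus, J\'onsson, and Gromov. The constant $\delta$ has not been optimized, but an exponential bound for spheres would need a different idea.

In dimension $d$, the analogous tube costs $(d-1)(d+2)$ facets, which suggests the growth rate $n^{n/((d-1)(d+2))}$. Our upper bound relies on Tutte's count of the links. Its analogue for $d\geq4$ is the exponential bound for spheres of dimension $d-1$, so we make no claim in those dimensions.

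\section{Acknowledgments and disclosure of AI use}
The use of cycle pairing was prompted by~\cite{Burnette}, and the use of planar links in a counting argument follows~\cite{CP}. The average over vertex orders and the operations on triangulations come from the face-number literature cited above. This manuscript was written by an AI system.

\end{document}
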